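\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\NDP}{\textsf{NDP}}
\newcommand{\EDP}{\textsf{EDP}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\slot}{\mathrm{slot}}
\newcommand{\port}{\mathrm{port}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\epsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Polynomial Hardness of Routing on Disjoint Paths\\ in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Node-Disjoint Paths problem (\NDP) asks to connect as many demand pairs as possible by disjoint paths in an undirected $N$-vertex graph. Its known approximation algorithms lose a polynomial factor. The best published lower bound, due to Chuzhoy, Kim and Nimavat, is $N^{\Omega(1/(\log\log N)^2)}$.

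We prove that \NDP{} has no efficient $N^{\eps}$-approximation, for some fixed $\eps>0$, unless 3SAT can be solved in time $2^{O(n/\log^A n)}$ for \emph{every} constant $A$. This holds on square grids, and it holds for both \NDP{} and Edge-Disjoint Paths on walls, which are planar and sub-cubic. The reduction is deterministic. Its main new ingredient is a way of hiding a long proof inside a sorting permutation, together with a rigidity theorem which shows that every large routing reveals such a permutation.
\end{abstract}

\section{Introduction}

An instance of Node-Disjoint Paths (\NDP) is an undirected graph on $N$ vertices with a list of \emph{demand pairs}, each consisting of a source and a destination. One has to connect as many pairs as possible by paths, no two of which meet. In Edge-Disjoint Paths (\EDP) the paths only have to avoid each other's edges. Both problems are solvable in polynomial time for a fixed number of pairs~\cite{RS}, and both have $O(\sqrt N)$-approximations~\cite{KS,CKS}. For \NDP, the factor improves to $\tilde O(N^{9/19})$ on planar graphs~\cite{CKL} and to $\tilde O(N^{1/4})$ on grids~\cite{CK}.

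The central question about these problems is whether a polynomial loss is necessary. In directed graphs it is~\cite{GKRSY}. In undirected graphs the lower bound was for a long time only $\log^{1/2-o(1)}N$~\cite{ACGKTZ}. Chuzhoy, Kim and Nimavat~\cite{CKN17}, whose work is our starting point, raised it to $2^{\Omega(\sqrt{\log N})}$. In~\cite{CKN18} they proved that grids are hard within $2^{\Omega(\log^{1-\eps}N)}$ unless \textsf{NP} has randomized quasi-polynomial algorithms, and within $N^{\Omega(1/(\log\log N)^2)}$ if $\mathsf{NP}\not\subseteq\mathsf{RTIME}(2^{n^\delta})$ for some $\delta>0$.

These bounds leave room for an $N^{o(1)}$-approximation, and nearby problems have one. Examples are \NDP{} on grids with all sources on the boundary~\cite{CKN18b}, and \EDP{} when each edge may be used twice~\cite{CL}.

\paragraph{Our Results and Techniques.}
We show that a polynomial loss is necessary, under the following worst-case assumption.

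\begin{hypothesis}\label{hyp}
For some constant $A$, satisfiability of 3SAT formulas with $n$ clauses cannot be decided in time $2^{O(n/\log^A n)}$.
\end{hypothesis}

\begin{theorem}\label{thm:NDP}
Under Hypothesis~\ref{hyp}, there is a constant $\eps>0$ such that \NDP{} has no polynomial-time $N^\eps$-approximation, even on square grids.
\end{theorem}

\begin{theorem}\label{thm:EDP}
Under Hypothesis~\ref{hyp}, there is a constant $\eps>0$ such that neither \EDP{} nor \NDP{} has a polynomial-time $N^\eps$-approximation on walls.
\end{theorem}

So the best approximation factor is $N^{\Theta(1)}$ for both problems, in general graphs and in sub-cubic planar graphs alike. Both theorems follow from an unconditional reduction.

\begin{theorem}\label{thm:red}
For every constant $A\ge1$ there are $\eps>0$ and a deterministic algorithm with the following properties. Given a 3SAT formula $\varphi$ with $n$ clauses, $n$ large enough, it runs in time $2^{O(n/\log^A n)}$ and outputs an $N$-vertex square grid, a set of demand pairs, and an integer $R$. If $\varphi$ is satisfiable, then $R$ pairs can be routed on node-disjoint paths, even in the wall of the grid. Otherwise every node-disjoint routing in the grid connects fewer than $R/N^\eps$ pairs.
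\end{theorem}

Hypothesis~\ref{hyp} is weaker than the Exponential Time Hypothesis (ETH). This matters because a refutation of ETH was announced in October 2026~\cite{OAI} (see also~\cite{SHpaper}); we have not examined its quantitative time bound. A running time of $2^{o(n)}$, or even $2^{n/\log^{100}n}$, is compatible with our hypothesis, which fails only if the saving in the exponent beats every power of $\log n$. To our knowledge, polynomial hardness had not been derived even from ETH or Gap-ETH.

On the other hand, Hypothesis~\ref{hyp} is stronger than the assumptions of~\cite{CKN18}, and than the Satisfiability Hypothesis~\cite{SH}, which only excludes time $2^{O(n^{1-\delta})}$. We do not prove polynomial hardness under those assumptions, and we do not estimate $\eps$. In Appendix~\ref{app:PGC} we show that the same hardness also follows from the Projection Games Conjecture~\cite{Mos}.

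The proof has two parts. The first reduces a constraint problem, which we call a \emph{label system}, to routing. As in~\cite{CKN18}, the terminals of a label form a block on a row of the grid, and the planar separator theorem cuts any routing into small pieces. We superimpose many copies of the instance so that the copies compete for the blocks. A random superposition of quasi-polynomial size was used for a related purpose in~\cite{CDGT}. Ours comes from groups of large girth, has polynomial size, and is applied at three nested scales.

The second part is the main one. We need a label system of size $2^{O(W)}$ with gap $2^{\Omega(W)}$, where $W$ is much smaller than $n$. The usual way to compress a formula lets a label assign a small random fraction of the variables~\cite{AIM,Din16}. But then the exponent of the gap tends to zero as the compression grows.

Instead, we encode the assignment by $k$ low-degree polynomials over a field of size $q\approx\log n$, and we set $W=k\log q$. We restrict each polynomial to a random subspace of constant dimension. The list of restrictions is too long to fit in a label. However, each restriction has only $o(\log n)$ bits, so the list has many repetitions, and the \emph{sorted} list has only $O(k)$ bits. Almost all the information is in the sorting permutation, and we never write this permutation down. We write down $k$ edges of a fixed pseudo-random bipartite graph, once in the original order and once in the sorted order. The source of a demand pair knows their left endpoints, and the destination knows their right endpoints. Our main lemma (Lemma~\ref{lem:sort}) shows that, in any large routing, the two lists are related by a permutation that is nearly independent of the edges. The routing is thus committed to the unsorted list of restrictions, and a low-degree test completes the argument.

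Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:label} defines the label system, and Section~\ref{sec:full} turns it into a routing instance. Sections~\ref{sec:yes} and~\ref{sec:no} analyze the two cases. Routine proofs and the extension to \EDP{} are in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We view a grid as a square subgraph of the lattice $\mathbb Z^2$. Its \emph{wall} keeps all horizontal edges, keeps the vertical edge from $(a,b)$ to $(a,b+1)$ only when $a+b$ is even, and then drops the vertices of degree $1$. A vertex may belong to several demand pairs. We call $\varphi$ a \textsc{Yes-Instance} if it is satisfiable, and a \textsc{No-Instance} otherwise. The constant $A$ is fixed, hidden constants may depend on it, and $n$ is large. Logarithms are to base $2$.

\paragraph{Entropy.}
We write $H$ for entropy and $I$ for mutual information. The \emph{deficiency} of a random variable $\xi$ with values in a set $S$ is $\log|S|-H(\xi)$. This is its divergence from the uniform distribution. The deficiency of a tuple is at least the sum of the deficiencies of its entries. For distributions $\mu,\nu$ and an event $\mathcal E$, data processing gives
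\begin{equation}\label{eq:KL}
\mu(\mathcal E)\le\frac{D(\mu\|\nu)+1}{\log(1/\nu(\mathcal E))}.
\end{equation}
To \emph{resample} $\xi$ given $Z$ is to draw a new variable from the law of $\xi$ given $Z$, independently of everything else given $Z$.

\paragraph{Polynomial Systems.}
Let $q$ be a prime with $\log n\le q\le2\log n$, and let $\F=\F_q$. A \emph{polynomial system} has unknown polynomials $F_1,\dots,F_k$ over $\F$ of total degree at most $d$, where $F_j$ has $m_j$ variables and $2\le m_j=O(1)$. It also has $\Theta(k)$ \emph{tests}. A test $\tau$ involves $O(1)$ indices $j$, written $j\in\tau$, and has its own tuple $a_\tau$ of $O(1)$ variables. It requires the polynomial identity
\[
\Phi_\tau\big(a_\tau,(F_j(a_{\tau,j}))_{j\in\tau}\big)\equiv0 .
\]
Here $a_{\tau,j}$ is a sub-tuple of $a_\tau$ of length $m_j$. The given polynomial $\Phi_\tau$ has degree $O(d)$ in $a_\tau$ and degree $O(1)$ in its other arguments.

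The next two lemmas follow from known PCP theorems by standard methods. We prove them in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:system}
There is an absolute constant $r\ge7$ for which the following holds. From $\varphi$ one can compute, in polynomial time, a polynomial system with
\[
\sqrt n\le k\le n/\log^{A+1}n,\qquad d=O\big((\log n)^{1/(2r)}\big),
\]
in which every index lies in at most $r-2$ tests. In a \textsc{Yes-Instance} some choice of polynomials passes all tests. In a \textsc{No-Instance} every choice fails $\Omega(k)$ tests.
\end{lemma}

\begin{lemma}\label{lem:list}
Let $\zeta>0$ be a small enough constant, and let $2\le m=O(1)$. For every function $\psi:\F^m\to\F$ there is a set $\mathcal F$ of $O(q^\zeta)$ polynomials of degree at most $d$ with the following property. Let $\ell:\F^r\to\F^m$ be a uniformly random linear map. Let $g$ be a random $r$-variate polynomial of degree at most $d$, arbitrarily correlated with $\ell$. Let $x\in\F^r$ be uniform and independent of $(\ell,g)$. Then
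\[
\Pr\big[g(x)=\psi(\ell(x))\text{ and }g\notin\{F\circ\ell:F\in\mathcal F\}\big]=O(q^{-\zeta}).
\]
\end{lemma}

From now on we fix the system of Lemma~\ref{lem:system}, and set $W=k\log q=O(n/\log^An)$.

\section{The Label System}\label{sec:label}

\begin{definition}
A \emph{label system} is a finite set $\Omega$ of \emph{transcripts}, with the following functions on it: \emph{labels} $\lab_i$ and \emph{slots} $\slot_i\in Q_i$ for $i=1,2,3$, and \emph{ports} $\port_i\in[\Delta_i]$ for $i=2,3$. We require that
\begin{itemize}
\item $\lab_i$ determines $\slot_i$, $\lab_2$ determines $\lab_1$, and $\slot_2$ determines $\slot_1$;
\item $|Q_2|\le|Q_3|$ and $|Q_2|\Delta_2=|Q_3|\Delta_3$.
\end{itemize}
We write $R_0=|Q_2|\Delta_2$. The \emph{size} of the system is $M=\max\{|\Omega|,R_0\}$. A \emph{perfect solution} is a set of $R_0$ transcripts on which $\slot_i$ determines $\lab_i$ for $i=1,2,3$, and $(\slot_i,\port_i)$ is injective for $i=2,3$.
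\end{definition}

Informally, one picks a label for each slot and collects the transcripts all of whose labels were picked. Labels $1$ and $2$ will be stored at the source of a demand pair, and label $3$ at its destination.

\paragraph{The Gadget.}
Let $X=\F^r$, $Y=\F^{r+1}$, $U=X\times Y\times\F$ and $V=X\times\F$. We always write a vertex of $U$ as $u=(x,y,s)$ and a vertex of $V$ as $v=(z,t)$; primes and subscripts carry over to the entries. A function $\lambda:X\times Y\times X\to\F$ defines a bipartite graph on $U\cup V$, the \emph{gadget}, by
\[
u\sim v\iff t=s+\lambda(x,y,z).
\]
Thus a vertex $u$ has exactly one neighbor for each $z\in X$. A random $\lambda$ has the following properties (see Appendix~\ref{app:omitted}).

\begin{lemma}\label{lem:gadget}
In time $2^{\poly(q)}$ one can find $\lambda$ such that:
\begin{description}
\item[(G1)] Two distinct vertices of $U$ have at most $2|X|/q$ common neighbors.
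\item[(G2)] The gadget contains no $K_{b,b}$, where $b=3r+4$.
\item[(G3)] Let $\mathcal A$ be a set of pairs $(u,u')\in U^2$ with $(x,y)\ne(x',y')$, and let $\mathcal B$ be a set of pairs $(v,v')\in V^2$. Suppose that each element of $X$ occurs at most $q^{1.2}$ times in each of the four roles $x,x',z,z'$. Then at most $2q^{0.4}|X|^2$ elements of $\mathcal A\times\mathcal B$ satisfy both $u\sim v$ and $u'\sim v'$.
\end{description}
\end{lemma}

\paragraph{Frames.}
A \emph{frame} $\ell$ assigns a value, called the \emph{anchor}, to the tuple $a_\tau$ of each test. It also specifies linear maps $\ell_j:\F^r\to\F^{m_j}$ for $j\in[k]$, as follows. To the tests containing $j$ we allot, once and for all, distinct basis vectors among $e_3,\dots,e_r$. The map $\ell_j$ sends the vector allotted to $\tau$ to the point $a_{\tau,j}$. The images of the other basis vectors, which include $e_1$ and $e_2$, are free parts of the frame. The frames form a vector space $\mathcal L$ of size $q^{\Theta(k)}$.

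\paragraph{Sorted Lists.}
Let $\mathcal G$ be the set of $r$-variate polynomials of degree at most $d$, in some fixed order. Then
\[
|\mathcal G|\le q^{(d+1)^r}=q^{O(\sqrt{\log n})}\le k .
\]
So there are at most $4^k$ non-decreasing sequences in $\mathcal G^k$. For $g\in\mathcal G$ and $x\in X$, let
\[
\hat g(x)=(g(e_1),\dots,g(e_r),g(x))\in Y .
\]

\paragraph{Transcripts.}
A transcript is a tuple $(\ell,g,u,v,u',v')$. Here $\ell\in\mathcal L$, the sequence $g\in\mathcal G^k$ is non-decreasing, $u,u'\in U^k$, and $v,v'\in V^k$. We require the following.
\begin{description}
\item[(T1)] $u_j\sim v_j$ and $u'_j\sim v'_j$ for all $j$.
\item[(T2)] $y'_j=\hat g_j(x'_j)$ for all $j$.
\item[(T3)] For every test $\tau$, the polynomial $\Phi_\tau$ vanishes at the anchor when each $F_j(a_{\tau,j})$ is replaced by the $i$th entry of $y_j$, where $e_i$ is the vector that $j$ allots to $\tau$.
\end{description}
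Let $p_j=\ell_j(x_j)$, and let $f_j$ be the last entry of $y_j$. Thus $p$ lies in $P=\prod_j\F^{m_j}$. The labels, slots and ports are:
\[
\begin{array}{c|c|c|c}
i&\lab_i&\slot_i&\port_i\\\hline
1&(p,f)&p&\\
2&(\ell,g,u,u')&(\ell,x,s)&z\\
3&(\ell,v,v')&(\ell,v')&x
\end{array}
\]
This is a label system with $Q_1=P$, $|Q_2|=|Q_3|=|\mathcal L||V|^k$ and $\Delta_2=\Delta_3=|X|^k$. Its size is $M=2^{\Theta(W)}$, and it can be listed in time $2^{O(W)}$.

Notice that no condition on a single transcript relates the primed edges to the unprimed ones. That relation will be forced by counting alone.

\section{The Full Construction}\label{sec:full}

We now turn an arbitrary label system of size $M$ into an instance of \NDP. The construction depends on a constant $\delta>0$, which is fixed in Section~\ref{sec:no}. We use the following groups, as in Margulis~\cite{Mar}.

\begin{lemma}\label{lem:group}
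For every $\kappa$ one can construct, in time $M^{O(\kappa)}$, a group of order $M^{O(\kappa)}$ and $M$ elements of it, such that no nonempty reduced word of length at most $2\kappa$ in these elements is the identity.
\end{lemma}
\begin{proof}
The matrices $B=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $B^{\mathsf T}$ freely generate a free group. Hence so do the matrices $B^iB^{\mathsf T}B^{-i}$ for $1\le i\le M$. A word of length at most $2\kappa$ in the latter has entries of size $M^{O(\kappa)}$. Take $\mathrm{SL}_2$ modulo an integer that exceeds this bound by $2$.
\end{proof}

\paragraph{Parameters.}
We define groups $\Gamma_3,\Gamma_2,\Gamma_1$ in this order, and write $h_i=M\prod_{j>i}|\Gamma_j|$ for $0\le i\le3$. Let $\kappa_i$ be the least positive integer with $h_i^{5/\kappa_i}\le M^\delta$. Let $\Gamma_i$ be the group of Lemma~\ref{lem:group} for $\kappa_i$, and let $\gamma_i$ map the values of $\lab_i$ injectively to its $M$ chosen elements. By induction, each $\kappa_i$ is bounded by a function of $\delta$, and so $h_0=M^{O_\delta(1)}$. We set
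\[
R=|\Gamma_1||\Gamma_2||\Gamma_3|\,R_0 .
\]

\paragraph{Demand Pairs.}
Each terminal is named by its side, source or destination, and by an \emph{address} with four fields. For every $c=(c_1,c_2,c_3)\in\Gamma_1\times\Gamma_2\times\Gamma_3$ and every transcript $\omega$, we create a demand pair with the following addresses:
\begin{align*}
\text{source:}&\quad\big((\slot_1,\,c_1\gamma_1(\lab_1)),\ \ (\slot_2,\,c_2\gamma_2(\lab_2)),\ \ c_3,\ \ \port_2\big),\\
\text{destination:}&\quad\big(c_1,\ \ c_2,\ \ (\slot_3,\,c_3\gamma_3(\lab_3)),\ \ \port_3\big).
\end{align*}
For $i=1,2,3$, a \emph{level-$i$ block} is a maximal set of terminals that are on the same side and agree in their first $i$ fields. It has at most $h_i$ terminals. All terminals together form the level-$0$ block.

\paragraph{The Grid.}
We place all terminals on the horizontal axis, first the sources and then the destinations, each in lexicographic order. The \emph{depth} of two terminals is the largest level of a block containing both. Consecutive terminals of depth $i$ are placed at distance $4h_i$. This has two consequences:
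\begin{itemize}
\item any two terminals of depth $i$ are at distance at least $4h_i$;
\item for $i\ge1$, a level-$i$ block spans a segment of the axis with at most $4h_i^2$ vertices.
\end{itemize}
All terminals fit in a segment of length $8h_0^2$. The graph is the square grid of side $20h_0^2$ centered on this segment. It has $N=M^{O_\delta(1)}$ vertices and is constructed in time $M^{O_\delta(1)}$.

\section{Yes-Instance Analysis}\label{sec:yes}

\begin{theorem}\label{thm:yes}
If $\varphi$ is a \textsc{Yes-Instance}, then $R$ demand pairs can be routed on node-disjoint paths in the wall.
\end{theorem}

The theorem is the combination of the next two lemmas.

\begin{lemma}
If $\varphi$ is a \textsc{Yes-Instance}, then the label system of Section~\ref{sec:label} has a perfect solution.
\end{lemma}
\begin{proof}
Let $F_1,\dots,F_k$ pass all tests. For each frame $\ell$, sort the polynomials $F_j\circ\ell_j$ to obtain $g$, and fix a permutation $\sigma$ with $g_{\sigma(j)}=F_j\circ\ell_j$. For each choice of the vectors $x,s,z$, put
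\[
y_j=\hat g_{\sigma(j)}(x_j),\qquad t_j=s_j+\lambda(x_j,y_j,z_j),\qquad u'_{\sigma(j)}=u_j,\qquad v'_{\sigma(j)}=v_j .
\]
This gives $R_0$ transcripts. On them $p$ determines $f$, because $f_j=F_j(p_j)$. Also $(\ell,x,s)$ determines $(g,u,u')$, and $(\ell,v')$ determines $v$. The transcript is determined by $(\ell,x,s,z)$. It is also determined by $(\ell,v',x)$, from which we recover $v$, then $y$, and then $s$.
\end{proof}

\begin{lemma}\label{lem:route}
If a label system has a perfect solution, then $R$ pairs of its \NDP{} instance can be routed on node-disjoint paths in the wall.
\end{lemma}
\begin{proof}
We select the $R$ pairs $(c,\omega)$ with $\omega$ in the solution. On these pairs slots determine labels. So the first $i\le3$ fields of either address determine $c_1,\dots,c_i$, and either whole address determines $(c,\omega)$. In particular, the selected terminals are distinct.

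Rank the selected pairs from $1$ to $R$ in lexicographic order of $(c_1,c_2,c_3,\omega)$. Two selected terminals of depth $i$ share $c_1,\dots,c_i$, so their ranks differ by less than $h_i$. Let $a_1<a_2<\cdots$ be the positions of the selected terminals, and let $\rho_1,\rho_2,\ldots$ be their ranks. Then
\[
a_{j+1}-a_j\ge2|\rho_{j+1}-\rho_j|+4 .
\]

We now use a form of the snake-like routing of~\cite{CKN17,CKN18}. Build a left-to-right path $\Pi$ in the wall through the points $(a_j,-2\rho_j)$, as follows. From one such point, take one or two steps to the right, until a vertical edge in the required direction is available. Alternate vertical and rightward steps until the next height is reached, and then continue to the right. The displayed inequality leaves enough room for this.

The path $\Pi$ meets each column in at most two vertices, which are consecutive. Hence its translates $\Pi+(0,2\rho)$, for $1\le\rho\le R$, are pairwise disjoint. They lie in the wall, since even vertical shifts preserve parity and $R\le h_0$. The translate by $2\rho$ contains both terminals of rank $\rho$.
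\end{proof}

\section{No-Instance Analysis}\label{sec:no}

\begin{theorem}\label{thm:no}
If $\delta$ is a small enough constant and $\varphi$ is a \textsc{No-Instance}, then every node-disjoint routing in the grid connects fewer than $R/M^\delta$ pairs.
\end{theorem}

Since $N=M^{O(1)}=2^{O(n/\log^An)}$, Theorems~\ref{thm:yes} and~\ref{thm:no} give Theorem~\ref{thm:red}, and hence Theorem~\ref{thm:NDP}.

A \emph{solution with error $e$} to a label system is a random transcript, jointly distributed with finite random variables $c_1,c_2,c_3$, such that:
\begin{description}
\item[(E1)] $H(\lab_i\mid c_1,\dots,c_i)\le\log|Q_i|+e$ for $i=1,2,3$;
\item[(E2)] $H(\slot_3,\port_3\mid c_1,c_2)\ge\log R_0-e$;
\item[(E3)] $H(\lab_i,\port_i\mid c_1,c_2,c_3)\ge\log R_0-e$ for $i=2,3$.
\end{description}
As $\log M=\Theta(W)$, Theorem~\ref{thm:no} follows from the next two lemmas.

\begin{lemma}\label{lem:paths}
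For any label system, a node-disjoint routing of at least $R/M^\delta$ pairs yields a solution with error $O(\delta\log M+1)$. The hidden constant is absolute.
\end{lemma}

\begin{lemma}\label{lem:sound}
There is a constant $\eta>0$ such that, for every large enough \textsc{No-Instance}, the label system of Section~\ref{sec:label} has no solution with error $\eta W$.
\end{lemma}

\subsection{From Paths to Entropy: Proof of Lemma~\ref{lem:paths}}

Represent each routed pair by one tuple $(c,\omega)$ that created it. The paths are disjoint, so either address of a routed pair determines its tuple.

Fix a level $i\in\{1,2,3\}$. Consider the level-$i$ blocks that contain an endpoint of a path, and let $m$ be their number. It is at most twice the number of paths. Take the union of the paths and of the segments spanned by these blocks. Contract each segment, and suppress all other vertices. The result is a planar graph on the $m$ blocks, in which every path has become a walk.

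By the planar separator theorem~\cite{LT}, for every $\rho$ we can delete $O(m/\sqrt\rho)$ vertices of this graph so that each remaining component has at most $\rho$ vertices. A segment meets at most $4h_i^2$ paths. So for a suitable $\rho=O(h_i^4)$, at most a quarter of the paths meet a deleted segment. We discard these paths, for each of the three levels. At least $R/(4M^\delta)$ tuples survive, and at each level the two ends of a surviving pair lie in the same component.

Call $(c_1,\dots,c_i)$ the \emph{level-$i$ copy} of a tuple. Let $n_i$ be the number of distinct values of $(c_1,\dots,c_i,\lab_i)$ among the survivors.

\begin{claim}\label{cl:count}
$n_i=O(M^{2\delta})\cdot|\Gamma_1|\cdots|\Gamma_i|\cdot|Q_i|$.
\end{claim}
\begin{proof}
Call a level-$i$ block \emph{shared} if it is a source block and $i\le2$, or if it is a destination block and $i=3$. There are at most $|\Gamma_1|\cdots|\Gamma_i||Q_i|$ shared blocks. For $i=2$ this uses that $\slot_2$ determines $\slot_1$.

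For each level-$i$ component, form a bipartite graph between the copies and the shared blocks of its survivors. It has one edge for each value of $(c_1,\dots,c_i,\lab_i)$, joining the copy to the block that this value determines. Conversely, the block and the label determine the copy. For $i=2$ this uses that $\lab_2$ determines $\lab_1$. So edges with a common endpoint have distinct labels.

A cycle that starts at a copy and has labels $L_1,\dots,L_{2j}$ therefore gives a reduced relation
\[
\gamma_i(L_1)\gamma_i(L_2)^{-1}\cdots\gamma_i(L_{2j-1})\gamma_i(L_{2j})^{-1}=1 .
\]
Hence the graph has girth greater than $2\kappa_i$. It has $O(h_i^5)$ vertices, because the component has $O(h_i^5)$ terminals. A graph with $\nu$ vertices and girth greater than $2\kappa$ has average degree $O(\nu^{1/\kappa})$, so here the average degree is $O(M^\delta)$.

It remains to add up the numbers of vertices over all components. Each shared block lies in one component. For $i\le2$, so does each copy, since a copy is a level-$i$ destination block. This proves the claim for $i\le2$, with $M^\delta$ in place of $M^{2\delta}$. For $i=3$, all tuples with the same $(c_1,c_2,\lab_2,c_3)$ have their sources in one level-$3$ block. So the copies contribute at most $|\Gamma_3|n_2$ vertices in total. The claim follows since $|Q_2|\le|Q_3|$.
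\end{proof}

Choose a survivor uniformly at random. In this paragraph we ignore additive errors of $O(\delta\log M+1)$. The survivor has entropy $\log R$. Its destination address determines it and ranges over a product set of size $R$. This gives (E2), and shows that $(c_1,c_2)$ has full entropy. Claim~\ref{cl:count} then gives (E1) for $i=1,2$. For $i=2,3$, the triple $(c,\lab_i,\port_i)$ determines an address and hence the survivor, which gives (E3). It also gives
\[
\log R\le H(c)+H(\lab_2\mid c_1,c_2)+\log\Delta_2\le H(c)+\log R_0 .
\]
So $c$ has full entropy, and Claim~\ref{cl:count} gives (E1) for $i=3$. \qed

\subsection{Gadget Analysis}

The rest of this section proves Lemma~\ref{lem:sound}. If the lemma is false, there is a sequence of \textsc{No-Instances}, with $n\to\infty$, that have solutions with error $o(W)$. We derive a contradiction, and all asymptotic notation refers to this sequence.

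We write $a\lesssim b$ for $a\le b+o(W)$, and $a\approx b$ for $|a-b|=o(W)$. A statement holds for \emph{most} $j\in[k]$ if the expected number of exceptions is $o(k)$. For random sets, $T\simeq T'$ means $\E|T\sd T'|=o(k)$. For $T\subseteq[k]$, the variable $v_T$ consists of $T$ and the entries $(v_j)_{j\in T}$.

We use two facts without comment. A random subset of $[k]$ has entropy at most $k=o(W)$. If two vectors with entries in a set of size $q^{O(1)}$ agree for most $j$, then each has entropy $o(W)$ given the other. When a bound is proved for every fixed $S\subseteq[k]$, it is uniform in $S$, because it applies to every sequence of such sets.

The three gadget properties give the following three lemmas.

\begin{lemma}\label{lem:spread}
Let $(u_j,v_j)_{j\in J}$ be random gadget edges, where $J\subseteq[k]$ is fixed. Let $Z$ be a random variable, and put $w=|J|\log|X|$.
\begin{enumerate}
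\item[(a)] If $H(x\mid Z)\gtrsim w$ and $H(z\mid u,Z)\gtrsim w$, then $H(v\mid Z)\gtrsim|J|\log|V|$.
\item[(b)] Let $\alpha$ be a variable that determines $u$, and suppose that $H(x\mid v,Z)\gtrsim w$ and $H(z\mid\alpha,Z)\gtrsim w$. If $H(\xi\mid\alpha,Z)\approx0$ and $H(\xi\mid v,Z)\approx0$, then $H(\xi\mid Z)\approx0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) All entropies are conditioned on $Z$. Resample $u$ given $(v,Z)$ to obtain $\bar u$. Then
\[
H(u,\bar u,v)=2H(u,v)-H(v)\gtrsim2H(u)+2w-H(v).
\]
Let $a$ be the expected number of $j$ with $u_j=\bar u_j$. By (G1),
\[
H(u,\bar u,v)\lesssim2H(u)-I(u;\bar u)+w-(|J|-a)\log q .
\]
Moreover, $I(u;\bar u)\ge H(x)-H(x\mid\bar u)\gtrsim a\log|X|\ge a\log q$. Together these give $H(v)\gtrsim w+|J|\log q=|J|\log|V|$.

(b) We have $H(x\mid v,Z,\xi)\gtrsim w$ and $H(z\mid\alpha,Z,\xi)\gtrsim w$. So part (a) applies with $(Z,\xi)$ in place of $Z$, and shows that $I(\xi;v\mid Z)\approx0$. Now add $H(\xi\mid v,Z)\approx0$.
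\end{proof}

The next lemma says that if the two ends of $k$ edges are nearly independent, then in each coordinate one end is fixed. Its proof conditions on a few random coordinates, a device we take from~\cite{RT}.

\begin{lemma}\label{lem:stars}
Let $(u_j,v_j)_{j\in[k]}$ be random gadget edges with $I(u;v\mid Z)\approx0$. There is a set $T\subseteq[k]$, determined by $(u,v,Z)$, with $H(v_T\mid Z)\approx0$ and $H(u_{T^c}\mid Z)\approx0$.
\end{lemma}
\begin{proof}
Write $I(u;v\mid Z)=\eta W$. Choose $\theta\to0$ so slowly that $\eta/\theta^2\to0$ and $\theta\log q\to\infty$. By the chain rule, adding an index $j$ to a set $J$ raises $I(u_J;v_J\mid Z)$ by at least $I(u_j;v_j\mid Z,u_J,v_J)$. Add $\lceil\theta k\rceil$ uniformly random indices one at a time. By averaging, there is a fixed set $J$ with $|J|\le\theta k$ such that $Z'=(Z,u_J,v_J)$ satisfies
\[
\frac1k\sum_jI(u_j;v_j\mid Z')\le\frac\eta\theta\log q .
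\]

Fix $j$ and a value of $Z'$. Call a value of $u_j$ or $v_j$ \emph{heavy} if its conditional probability is at least $q^{-\theta}$, and \emph{light} otherwise. Let $\rho$ be the probability that independent samples of $u_j$ and $v_j$ are both light and adjacent. Take $b$ independent samples of each. By two applications of Jensen's inequality, all $b^2$ pairs are light and adjacent with probability at least $\rho^{b^2}$. By (G2), this event forces two light samples on one side to coincide, which has probability at most $b^2q^{-\theta}$. Hence $\log(1/\rho)=\Omega(\theta\log q)$.

By~\eqref{eq:KL}, the expected fraction of $j$ for which $u_j$ and $v_j$ are both light is $O(\eta/\theta^2+1/(\theta\log q))=o(1)$. Let $T$ be the set of $j$ for which $v_j$ is heavy. A variable has at most $q^\theta$ heavy values, so $H(v_T\mid Z')\approx0$ and $H(u_{T^c}\mid Z')\approx0$. Finally, $H(Z'\mid Z)=O(\theta W)$.
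\end{proof}

\begin{lemma}\label{lem:rigid}
Let $(u,v)$ and $(u',v')$ be two jointly distributed gadget edges, where $y'$ is a fixed function of $x'$. Suppose that $H(u\mid u')$, $H(v\mid v')$, and the deficiencies of $(x,v)$ and $(x',v')$ are all $o(\log q)$. Then $(x,y)=(x',y')$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the set of pairs $(u,u')$ with $\Pr[u\mid u']\ge q^{-0.1}$. By Markov's inequality it has probability $1-o(1)$. Each $x'$ allows only $q$ values of $u'$, so it occurs in at most $q^{1.1}$ pairs. Hence at most $q^{-0.1}|X|$ values of $x$ occur in more than $q^{1.2}$ pairs. By~\eqref{eq:KL} these values have probability $o(1)$, and we remove their pairs from $\mathcal A$. Define a set $\mathcal B$ of pairs $(v,v')$ in the same way.

Now remove from $\mathcal A$ the pairs with $(x,y)=(x',y')$. By (G3), if $(u,u')\in\mathcal A$ and $(v,v')\in\mathcal B$, then $(x',v')$ lies in a fixed set of size at most $2q^{0.4}|X|^2=2q^{-0.6}|X||V|$. By~\eqref{eq:KL} this has probability $o(1)$.
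\end{proof}

\subsection{Recovering the Sorting Permutation}

Put $\alpha=(u,u')$, $\beta=(v,v')$ and $D=(c_1,c_2,\ell,g)$. By (E2), the pair $(\ell,v')$ has deficiency $o(W)$ given $(c_1,c_2)$. Also $H(g)\le2k=o(W)$. Subtracting (E1) from (E3) shows that each port has deficiency $o(W)$ given its label and $c_1,c_2,c_3$. Recall that $k\log|X|=rW$ and $k\log|V|=(r+1)W$. We obtain
\begin{equation}\label{eq:four}
\begin{aligned}
H(\alpha\mid D)&\lesssim(r+1)W,&\qquad H(z\mid\alpha,D)&\gtrsim rW,\\
H(v'\mid D)&\gtrsim(r+1)W,&H(x\mid\beta,D)&\gtrsim rW.
\end{aligned}
\end{equation}
These four inequalities force the primed edges to be a rearrangement of the unprimed ones, in the following sense.

\begin{lemma}\label{lem:sort}
There is a random map $\sigma^*:[k]\to[k]$, on an extension of the probability space, such that $I(\sigma^*;\alpha,\beta\mid D)\approx0$, and $(x_j,y_j)=(x'_{\sigma^*(j)},y'_{\sigma^*(j)})$ for most $j$.
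\end{lemma}

The proof has six steps. Throughout, all entropies and all resamplings are conditioned on $D$. By (T2), $y'_i$ is then a fixed function of $x'_i$. So $u'_i$ takes $|V|$ values, and the edge $(u'_i,v'_i)$ is parametrized bijectively by $(x'_i,v'_i)$, and also by $(u'_i,z'_i)$.

\paragraph{Step 1: The Primed Edges Carry All the Information.}
We show that
\begin{equation}\label{eq:det}
H(\beta\mid v)\approx0,\qquad H(\beta\mid v')\approx0,\qquad H(\alpha\mid u')\approx0 .
\end{equation}
Lemma~\ref{lem:spread}(a) gives $H(v)\approx(r+1)W$. Hence
\[
H(\alpha\mid v)=H(\alpha)+H(v\mid\alpha)-H(v)\lesssim rW\lesssim H(x\mid\beta)\le H(\alpha\mid v,v'),
\]
and so $I(u';v'\mid v)\approx0$. Lemma~\ref{lem:stars}, applied to the primed edges, gives a set $T$ with $H(v'_T\mid v)\approx0$ and $H(u'_{T^c}\mid v)\approx0$. Since also $H(u'_{T^c}\mid\alpha)\approx0$, Lemma~\ref{lem:spread}(b) gives $H(u'_{T^c})\approx0$. A vertex of $U$ has $|V|/q$ neighbors, so
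\[
(r+1)W\lesssim H(v'\mid u'_{T^c})\le(r+1)W-\E|T^c|\log q .
\]
Thus $T\simeq[k]$ and $H(\beta\mid v)\approx0$. Then $H(\beta)\lesssim(r+1)W\lesssim H(v')$, and so $H(\beta\mid v')\approx0$.

Next, $H(v'\mid\alpha)\gtrsim H(v\mid\alpha)\gtrsim rW\ge H(v'\mid u')$. So $I(\alpha;v'\mid u')\approx0$, and hence $I(u;v\mid u')\approx0$. Lemma~\ref{lem:stars} gives a new set $T$ with $H(v_T\mid u')\approx0$ and $H(u_{T^c}\mid u')\approx0$. Now
\[
rW\lesssim H(z\mid\alpha,v_T)\le\E|T^c|\log|X| .
\]
Thus $T\simeq\emptyset$, which completes the proof of~\eqref{eq:det}.

By~\eqref{eq:four}, $H(x,v)\ge H(v)+H(x\mid\beta)\gtrsim(2r+1)W$. By~\eqref{eq:det}, the same bound holds for $H(u',v')$. Therefore
\begin{equation}\label{eq:unif}
\text{both $(x,v)$ and $(x',v')$ have deficiency $o(W)$.}
\end{equation}

\paragraph{Step 2: Matching Sets of Coordinates.}
We show that for every fixed $S\subseteq[k]$ there is a set $T(S)$, determined by $(D,\alpha,\beta)$, with
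\begin{equation}\label{eq:TS}
H(v_{T(S)}\mid v'_S)\approx0,\qquad H(u_{T(S)^c}\mid u'_{S^c})\approx0 .
\end{equation}
Let $Z=(v'_S,u'_{S^c})$, so that $H(Z)\le(r+1)W$. By~\eqref{eq:unif}, $H(u',v'\mid Z)\gtrsim rW$. On the other hand, $H(u'\mid Z)\le|S|\log|X|$ and $H(v'\mid Z)\le|S^c|\log|X|$. So $I(u';v'\mid Z)\approx0$, and by~\eqref{eq:det} also $I(u;v\mid Z)\approx0$. Let $T=T(S)$ be the set given by Lemma~\ref{lem:stars}.

The variable $v_T$ has entropy $o(W)$ given $(u'_{S^c},v'_S)$. By~\eqref{eq:det}, it also has entropy $o(W)$ given $(v'_{S^c},v'_S)$. Apply Lemma~\ref{lem:spread}(b) to the primed edges indexed by $S^c$, conditioned on $v'_S$; its hypotheses hold by~\eqref{eq:unif}. This gives the first half of~\eqref{eq:TS}. The second half follows in the same way from the primed edges indexed by $S$, conditioned on $u'_{S^c}$.

\paragraph{Step 3: The Matching Is Canonical and Linear.}
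Let $T$ be any random set with $H(v_T\mid v'_S)\approx0$. Then
\[
k\log|X|\lesssim H(z\mid\alpha)\lesssim H(v'_S\mid\alpha)+\E|T^c|\log|X|\le(|S|+k-\E|T|)\log|X| ,
\]
so $\E|T|\le|S|+o(k)$. The same size bound holds if $H(u_T\mid u'_S)\approx0$, by the same computation starting from $H(x\mid\beta)$. Applying these bounds to $T(S)$ and $T(S)^c$ gives $\E|T(S)|=|S|\pm o(k)$. Applying them to $T\cup T(S)$ and $T\cup T(S)^c$ gives a maximality property:
\begin{equation}\label{eq:max}
\begin{aligned}
H(v_T\mid v'_S)\approx0&\ \Longrightarrow\ T\setminus T(S)\simeq\emptyset,\\
H(u_T\mid u'_{S^c})\approx0&\ \Longrightarrow\ T\cap T(S)\simeq\emptyset .
\end{aligned}
\end{equation}

Let $S_1$ and $S_2$ be disjoint, and put $T=T(S_1)\cap T(S_2)$. Then
\[
H(v_T)\le H(v_T\mid v'_{S_1})+H(v_T\mid v'_{S_2})+I(v'_{S_1};v'_{S_2})\approx0 .
\]
The size bound, with $S=\emptyset$, gives $T\simeq\emptyset$. By~\eqref{eq:max}, both $T(S_1)$ and $T(S_2)$ lie in $T(S_1\cup S_2)$, up to an expected $o(k)$ elements. Comparing sizes, we get $T(S_1\cup S_2)\simeq T(S_1)\sd T(S_2)$. For arbitrary $S$ and $S'$, apply this to each two of the sets $S\setminus S'$, $S'\setminus S$ and $S\cap S'$. The result is
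\begin{equation}\label{eq:lin}
T(S\sd S')\simeq T(S)\sd T(S').
\end{equation}

\paragraph{Step 4: Matching Single Coordinates.}
We use the linearity test~\cite{BLR,BCHKS}: if a function $\F_2^k\to\F_2$ violates additivity on a $\rho$-fraction of pairs, then it differs from some linear function on at most a $\rho$-fraction of points. For each outcome and each $j$, apply this to the indicator of $j\in T(S)$, as a function of $S$. We obtain a set $B_j\subseteq[k]$, determined by $(D,\alpha,\beta)$, such that
\[
T(S)\simeq\{j:|B_j\cap S|\text{ is odd}\}
\]
on average over a uniform $S$. This then holds for every fixed $S$, because $T(S)\simeq T(S')\sd T(S\sd S')$ for a uniform $S'$.

Taking $S=[k]$ shows that $|B_j|$ is odd for most $j$. Now let $S$ contain each index independently with probability $1/4$. Then $|B_j\cap S|$ is odd with probability $(1-2^{-|B_j|})/2$. This is $1/4$ if $|B_j|=1$, and at least $7/16$ if $|B_j|\ge3$. Since $\E|T(S)|=k/4\pm o(k)$, most $B_j$ are singletons. Let $\sigma(j)$ be the element of $B_j$ in that case, and $1$ otherwise. Then
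\begin{equation}\label{eq:sigma}
T(S)\simeq\sigma^{-1}(S)\qquad\text{for every }S .
\end{equation}

\paragraph{Step 5: Making the Map Independent of the Edges.}
Write $\sigma=\sigma(\alpha,\beta)$. Resample $\alpha$ given $\beta$ to obtain $\bar\alpha$, and let $\bar\sigma=\sigma(\bar\alpha,\beta)$. The pair $(\bar\sigma,\beta)$ has the same law as $(\sigma,\beta)$. So $H(v_{\bar\sigma^{-1}(S)}\mid v'_S)\approx0$ for every $S$. By~\eqref{eq:max} and~\eqref{eq:sigma},
\[
\bar\sigma^{-1}(S)\setminus\sigma^{-1}(S)\simeq\emptyset .
\]
For a uniform $S$, each $j$ with $\bar\sigma(j)\ne\sigma(j)$ lies in this set with probability $1/4$. Hence $\bar\sigma(j)=\sigma(j)$ for most $j$. The second line of~\eqref{eq:max} gives the same conclusion when $\beta$ is resampled given $\alpha$.

Continue the walk: draw $\bar\beta$ given $\bar\alpha$, and then $\alpha^*$ given $\bar\beta$, each time from the conditional law of the original pair. Let $\sigma^*=\sigma(\alpha^*,\bar\beta)$. By three applications of the previous paragraph, $\sigma^*(j)=\sigma(j)$ for most $j$.

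Let $(\bar u,\bar v)$ be the unprimed edges of $(\bar\alpha,\bar\beta)$. They satisfy
\[
H(\bar x\mid\beta)=H(x\mid\beta)\gtrsim rW,\qquad H(\bar z\mid\bar u,\beta)\ge H(\bar z\mid\bar\alpha,\beta)=H(z\mid\alpha)\gtrsim rW .
\]
Lemma~\ref{lem:spread}(a), with $Z=\beta$, gives $I(\bar v;\beta)\approx0$. By data processing and~\eqref{eq:det},
\[
I(\sigma^*;\alpha,\beta)\le I(\bar\beta;\beta)\approx0 .
\]

\paragraph{Step 6: Matched Edges Agree.}
From now on we also condition on $\sigma^*$. By Step 5, property~\eqref{eq:unif} remains true, and~\eqref{eq:TS} holds with $(\sigma^*)^{-1}(S)$ in place of $T(S)$. Put
\[
J_i=(\sigma^*)^{-1}(i),\qquad\alpha^i=(u'_i,u_{J_i}),\qquad\beta^i=(v'_i,v_{J_i}),\qquad\Lambda=\log(|X||V|).
\]
Write $\alpha^S=(\alpha^i)_{i\in S}$, and define $\beta^S$ likewise. By~\eqref{eq:TS},
\[
H(\alpha^S)\lesssim|S|\log|V|,\qquad H(\beta^S)\lesssim|S|\log|V|,\qquad H(\alpha^S,\beta^S)\lesssim|S|\Lambda .
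\]

Let $S$ be uniform and independent of everything else. Put $S_i=S\cap[i-1]$ and $Z_i=(S_i,\alpha^{S_i},\beta^{S_i})$. The event $i\in S$ has probability $1/2$ and is independent of $S_i$. So the chain rule gives
\begin{equation}\label{eq:up}
\sum_iH(\alpha^i\mid Z_i)\le2\,\E_SH(\alpha^S)\lesssim k\log|V| ,
\end{equation}
and the same holds for the $\beta^i$. Now let either $\xi_i=(x'_i,v'_i)$ for all $i$, or $\xi_i=(x_{J_i},v_{J_i})$ for all $i$. In both cases $H(\xi)\gtrsim k\Lambda$ by~\eqref{eq:unif}. Summing over $i\notin S$ this time, we get
\begin{equation}\label{eq:low}
\sum_iH(\xi_i\mid Z_i)\ge2\,\E_SH(\xi\mid\alpha^S,\beta^S)\gtrsim2(k\Lambda-k\Lambda/2)=k\Lambda .
\end{equation}

By the first case of~\eqref{eq:low}, the edge $(u'_i,v'_i)$ has deficiency $o(\log q)$ given $Z_i$, on average over $i$. Hence $\sum_iH(u'_i\mid Z_i)$ and $\sum_iH(v'_i\mid Z_i)$ are both $\gtrsim k\log|V|$. Comparing with~\eqref{eq:up},
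\[
\sum_iH(u_{J_i}\mid u'_i,Z_i)\approx0,\qquad\sum_iH(v_{J_i}\mid v'_i,Z_i)\approx0 .
\]
Consequently, in the second case of~\eqref{eq:low}, the terms exceed $\Lambda$ by only $o(W)$ in total. A term is zero if $J_i$ is empty, so most $J_i$ are nonempty. As the $J_i$ partition $[k]$, most of them are singletons $\{j\}$. For these, \eqref{eq:low} shows that $(x_j,v_j)$ has average deficiency $o(\log q)$ given $Z_i$.

By Markov's inequality, with probability $1-o(1)$ over a uniform $i$ and the value of $(D,\sigma^*,Z_i)$, we have $J_i=\{j\}$, and the conditional law of $(u_j,v_j,u'_i,v'_i)$ satisfies the hypotheses of Lemma~\ref{lem:rigid}. That lemma completes the proof of Lemma~\ref{lem:sort}. \qed

\subsection{Recovering the Polynomials}

We now finish the proof of Lemma~\ref{lem:sound}. In this subsection we condition only on $(c_1,c_2)$. Put $g^*_j=g_{\sigma^*(j)}$. By Lemma~\ref{lem:sort}, (T2) and~\eqref{eq:four},
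\begin{equation}\label{eq:gstar}
y_j=\hat g^*_j(x_j)\text{ for most }j,\qquad H(x\mid\ell,g^*)\gtrsim rW .
\end{equation}
By (E2), $\ell$ has deficiency $o(W)$. By (E1), $H(p,f)\lesssim\log|P|$. We first show that each $f_j$ depends essentially on $p_j$ alone. Write $P_S=\prod_{j\in S}\F^{m_j}$.

\begin{claim}\label{cl:local}
We have $H(p)\gtrsim\log|P|$, and $H(p_S,f_S)\lesssim\log|P_S|$ for every $S\subseteq[k]$.
\end{claim}
\begin{proof}
Resample $(x,f)$ given $(\ell,g^*,x_S)$ to obtain $(\bar x,\bar f)$, and let $\bar p_j=\ell_j(\bar x_j)$. By~\eqref{eq:gstar}, the triple $(\ell,x,\bar x_{S^c})$ has deficiency $o(W)$.

Call $j\in S$ \emph{degenerate} if the first two entries of $x_j$ vanish. Call $j\notin S$ degenerate if the first two entries of $x_j$ and of $\bar x_j$ form a singular matrix. Under the uniform law these events have probability $O(1/q)$. So by~\eqref{eq:KL}, most $j$ are not degenerate.

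Given $(x,\bar x)$, the pair $(p,\bar p_{S^c})$ is a linear function of $\ell$. This function is onto in the non-degenerate coordinates, since the vectors $\ell_j(e_1)$ and $\ell_j(e_2)$ are free. A linear surjection does not increase deficiency, so
\[
H(p,\bar p)\gtrsim\log|P|+\log|P_{S^c}| .
\]
The case $S=[k]$ is the first assertion.

By~\eqref{eq:gstar}, $f_S$ and $\bar f_S$ differ in an expected $o(k)$ entries. Hence $H(p,f_S)$ and $H(\bar p,f_S)$ are both $\lesssim\log|P|$. Each of these two pairs determines $(p_S,f_S)$. By submodularity,
\[
H(p_S,f_S)\le H(p,f_S)+H(\bar p,f_S)-H(p,\bar p)\lesssim\log|P_S| .\qedhere
\]
\end{proof}

Let $S$ contain each index independently with probability $\theta$, and put $Z=(c_1,c_2,S,p_S,f_S)$. As in~\eqref{eq:up},
\[
\sum_jH(p_j,f_j\mid Z)\le\theta^{-1}\,\E_SH(p_S,f_S)\le\log|P|+o(W)/\theta .
\]
Let $\theta\to0$ so slowly that the last term is $o(W)$. Conditioning on $Z$ lowers entropies by only $O(\theta W)$, so $\sum_jH(p_j\mid Z)\gtrsim\log|P|$. It follows that each of the following quantities is $o(\log q)$, on average over the index and the value of $Z$:
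\begin{enumerate}
\item[(i)] the entropy of $f_j$ given $p_j$;
\item[(ii)] the deficiency of $x_j$ given $(\ell_j,g^*_j)$;
\item[(iii)] the deficiency of the linear map $\ell_j$, and that of the anchor $a_\tau$.
\end{enumerate}
Item (ii) follows from~\eqref{eq:gstar}. For (iii), split $[k]$ into $O(1)$ classes so that no two indices in a class share a test. The maps $\ell_j$ in one class then consist of disjoint sets of coordinates of $\ell$.

Fix $j$ and a value of $Z$, and let $\zeta$ be a small constant. Given $p_j$, at most $q^{\zeta/2}$ values of $f_j$ have probability at least $q^{-\zeta/2}$. Arrange these values into at most $q^{\zeta/2}$ functions $\psi:\F^{m_j}\to\F$. Let $\mathcal F_j$ be the union of their lists from Lemma~\ref{lem:list}. It has size $O(q^{2\zeta})$ and depends only on $j$ and $Z$.

Consider the event that $g^*_j(x_j)=\psi(p_j)$ for one of these functions, but $g^*_j\ne F\circ\ell_j$ for all $F\in\mathcal F_j$. We compare the true law with a reference law, in which $\ell_j$ is uniform, $g^*_j$ has its true law given $\ell_j$, and $x_j$ is uniform and independent. By Lemma~\ref{lem:list}, the event has reference probability $O(q^{-\zeta/2})$. By (ii) and (iii), the divergence of the true law from the reference law is $o(\log q)$ on average. So by~\eqref{eq:KL}, the event fails for most $j$.

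On the other hand, by (i), Markov's inequality and~\eqref{eq:gstar}, for most $j$ we do have $g^*_j(x_j)=f_j=\psi(p_j)$ for one of the functions $\psi$. Hence for most $j$ there is $F_j\in\mathcal F_j$ with $g^*_j=F_j\circ\ell_j$. Set $F_j=0$ for the remaining $j$.

Each index lies in $O(1)$ tests. So, apart from an expected $o(k)$ tests $\tau$, every $j\in\tau$ has such an $F_j$ and satisfies $y_j=\hat g^*_j(x_j)$. The values used in (T3) are then the values $F_j(a_{\tau,j})$, and the identity of test $\tau$ holds at its anchor.

Given $Z$, there are $q^{O(\zeta)}$ ways to choose $(F_j)_{j\in\tau}$ from the lists. A choice that fails the test satisfies its identity at only an $O(d/q)$ fraction of the anchors, by the Schwartz--Zippel lemma. For small $\zeta$, all these anchors together form a fraction at most $q^{-1/2}$. By (iii) and~\eqref{eq:KL}, the true anchor is among them for an expected $o(k)$ tests.

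Thus in some outcome $F_1,\dots,F_k$ fail only $o(k)$ tests. This contradicts Lemma~\ref{lem:system} and proves Lemma~\ref{lem:sound}. \qed

\appendix
\section*{Appendix}

\section{Proofs Omitted from Sections~\ref{sec:prelim} and~\ref{sec:label}}\label{app:omitted}

\subsection{Proof of Lemma~\ref{lem:system}}

We use two known results. The first is Spielman's systematic binary code, which has constant rate, constant relative distance, and linear-size encoding circuits~\cite{Spi}. The second is Dinur's assignment tester~\cite{Din07} (see also~\cite{GM}). For every constant $\rho>0$, it converts a circuit of size $s$, in polynomial time, into a CNF formula of bounded width with $s\log^{O(1)}s$ clauses, over the inputs and some auxiliary variables. Every accepted input extends to a satisfying assignment. If an input is at relative distance at least $\rho$ from all accepted inputs, then every extension violates a constant fraction of the clauses. The idea of running one tester on many inputs in parallel is from~\cite{GLRSW}.

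After a linear increase in size, we may assume that each variable of $\varphi$ occurs $O(1)$ times. Let $\Sigma\subseteq\F$ have size $\lceil(\log n)^{1/(2r)}\rceil$, let $m\ge2$ be a constant, and put $L=|\Sigma|^m$. Split the variables into $L$ groups of size $O(n/L)$, indexed by $\Sigma^m$. For $a=(a^1,a^2,a^3)\in\Sigma^{3m}$, let $\varphi_a$ consist of the clauses whose $i$th variable lies in group $a^i$, for $i=1,2,3$. It has $O(n/L)$ clauses.

Consider the following circuit on four words $w_0,\dots,w_3$ of length $\Theta((n/L)\log n)$. It checks that they are codewords, and that $w_0$ encodes a list of clauses. It then checks that each clause is satisfied when its $i$th variable is looked up in the string encoded by $w_i$. With sorting networks for the look-ups, the circuit has size $(n/L)\log^{O(1)}n$. Let $\Psi$ be the formula that the tester produces for it. It has $(n/L)\log^{O(1)}n$ clauses, with an exponent that does not depend on $m$. By repeating all clauses, we may assume that there are at least $\sqrt n$.

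We run $\Psi$ for all $a$ at once. In run $a$, the word $w_0$ encodes $\varphi_a$, and $w_i$ should encode the assignment to group $a^i$. Each bit of $w_0$ is then a known table on $\Sigma^{3m}$. Each auxiliary variable is an unknown table on $\Sigma^{3m}$. For each position of the code there is one unknown table on $\Sigma^m$, which $w_i$ reads at $a^i$. Tables are represented by their interpolating polynomials.

Create an unknown polynomial for each occurrence of an unknown table in a clause of $\Psi$. Join the occurrences of the same table by equality tests along an expander of absolutely bounded degree, as in~\cite{PY}. For each clause, create $3m$ further unknowns $G_1,\dots,G_{3m}$ and the test
\[
\prod_{\text{positive literals}}(1-F)\prod_{\text{negative literals}}F\ \equiv\ \sum_{i=1}^{3m}G_i(a)\prod_{h\in\Sigma}(a_i-h).
\]
Here $F$ is the polynomial of the literal, evaluated at the appropriate part of $a$. A polynomial vanishes on $\Sigma^{3m}$ if and only if it has the form on the right, and the $G_i$ can then be taken to have no larger degree (see~\cite{BS}). So $d=O(|\Sigma|)$ suffices, and in a \textsc{Yes-Instance} all tests can be passed.

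The number of tests containing an unknown is bounded by an absolute constant, and this fixes $r$. The numbers of unknowns and of tests are both proportional to the number of clauses of $\Psi$. A large enough constant $m$ therefore gives $k\le n/\log^{A+1}n$.

Now let $\varphi$ be a \textsc{No-Instance}, and suppose that some polynomials fail only $\eta k$ tests. For each table, take the most common polynomial among its occurrences. By expansion, only $O(\eta k)$ occurrences differ from it. Read an entry of the table as $1$ if this polynomial equals $1$ there, and as $0$ otherwise. Then all but $O(\eta k)$ clauses of $\Psi$ are satisfied in every run.

Decode the word of each group to a nearest codeword. The resulting assignment violates some $\varphi_a$. So every accepted input differs from the decoded input of run $a$ in at least one of the four codewords. Hence the actual input of run $a$ is at constant relative distance from all accepted inputs. That run violates a constant fraction of $\Psi$, and so $\eta=\Omega(1)$. \qed

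\subsection{Proof of Lemma~\ref{lem:list}}

We use the line-point test of Arora and Sudan~\cite{AS}, in the form proved in~\cite{HKSS}. There is a constant $c>0$ with the following property. Let $\rho>\rho_0>(d/q)^c$, and assign to each line of $\F^m$ a polynomial of degree at most $d$. If these polynomials agree with a function at a random point of a random line with probability at least $\rho$, then the function agrees with some polynomial of degree at most $d$ on a fraction at least $\rho-\rho_0$ of $\F^m$.

We have $d+1\le q^{1/10}$, so we may take $\rho=q^{-\zeta}$ and $\rho_0=\rho/2$. Let $\mathcal F$ consist of the polynomials of degree at most $d$ that agree with $\psi$ on a fraction at least $\rho/4$ of the points. Two such polynomials agree with each other on a fraction at most $d/q$. By inclusion--exclusion, $|\mathcal F|=O(1/\rho)$.

Let $B$ be the set of points where $\psi$ agrees with a member of $\mathcal F$, and replace the values of $\psi$ on $B$ by random ones. A given polynomial matches $\rho q^m/8$ of the new values with probability $2^{-\Omega(\rho q^m)}$. There are at most $q^{(d+1)^m}$ polynomials, so for some choice of the new values none does. The modified function then has agreement less than $\rho/2$ with every polynomial of degree at most $d$. So it passes the line-point test with probability less than $\rho$, for every assignment of polynomials to lines, including a randomized one.

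Write $x=x^0+\nu x^1$, with $x^0,x^1\in\F^r$ and $\nu\in\F$ uniform and independent. Up to statistical distance $O(1/q)$, the map $\nu\mapsto\ell(x^0+\nu x^1)$ is a uniformly random line. The restriction of $g$ assigns it a polynomial that is independent of $\nu$. Hence
\[
\Pr[g(x)=\psi(\ell(x))\text{ and }\ell(x)\notin B]\le\rho+O(1/q).
\]
If instead $\ell(x)\in B$ and $g(x)=\psi(\ell(x))$, then $g(x)=F(\ell(x))$ for some $F\in\mathcal F$. This happens with $g\ne F\circ\ell$ with probability at most $|\mathcal F|d/q=O(\rho)$. \qed

\subsection{Proof of Lemma~\ref{lem:gadget}}

We show that a uniformly random $\lambda$ has each property with probability $1-o(1)$. Exhaustive search then takes time $2^{\poly(q)}$.

(G1) Two distinct vertices of $U$ with the same $(x,y)$ have no common neighbor. For any other two, the number of common neighbors is binomial with mean $|X|/q$. Apply the Chernoff bound and a union bound.

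(G2) In a copy of $K_{b,b}$, the left vertices have distinct $(x,y)$ and the right vertices have distinct $z$. So its edges depend on distinct entries of $\lambda$. The expected number of copies is at most $(|U||V|)^bq^{-b^2}=q^{3(r+1)b-b^2}=o(1)$.

(G3) Put $w=q^{1.2}$, and fix $\mathcal A$ and $\mathcal B$. Each has at most $w|X|$ elements. An element of $\mathcal A\times\mathcal B$ depends on two distinct entries of $\lambda$, and is counted with probability $q^{-2}$. So the expected count is at most $q^{0.4}|X|^2$.

An entry of $\lambda$ affects at most $2w^2$ elements, and these numbers sum to at most $2w^2|X|^2$ over all entries. By McDiarmid's inequality, the count exceeds its mean by $|X|^2$ with probability at most $\exp(-|X|^2/(2w^4))$. There are $\exp(O(w|X|\log q))$ choices of $(\mathcal A,\mathcal B)$. The union bound succeeds because $|X|\ge q^7$, while $w^5=q^6$. \qed

\section{Hardness of \EDP{} in Sub-Cubic Planar Graphs}

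We prove Theorem~\ref{thm:EDP}. Take the wall of the grid from Theorem~\ref{thm:red}, with the same demand pairs. In a \textsc{Yes-Instance}, it has $R$ node-disjoint paths, which are also edge-disjoint. In a \textsc{No-Instance}, a node-disjoint routing in the wall is also one in the grid, so it has fewer than $R/N^\eps$ paths.

Consider a set $\mathcal P$ of edge-disjoint paths in the wall. All degrees are at most $3$. So two paths can meet only at an endpoint of one of them, and each endpoint of a path lies on at most two other paths. Hence at most $4|\mathcal P|$ pairs of paths meet. By Tur\'an's theorem, at least $|\mathcal P|/9$ of the paths are pairwise node-disjoint. The gap for \EDP{} is therefore at least $N^\eps/9$. \qed

\section{Hardness from the Projection Games Conjecture}\label{app:PGC}

We use the conjecture of~\cite{Mos} in the regime of polynomially small error, in the following form. For some $\zeta>0$, it is \textsf{NP}-hard to tell whether an explicitly listed projection game of size $m$, on a biregular bipartite graph, has value $1$ or value at most $m^{-\zeta}$.

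\begin{theorem}
Under this conjecture, for some $\eps>0$ it is \textsf{NP}-hard to approximate \NDP{} on grids, and \EDP{} on walls, within $N^\eps$.
\end{theorem}
\begin{proof}
Let $Q_2$ and $Q_3$ be the two sides of the game, with $|Q_2|\le|Q_3|$. A transcript is an edge together with an accepted pair of answers. For $i=2,3$, the slot is the endpoint in $Q_i$, the label is that endpoint with its answer, and the port is the index of the edge at that endpoint. Label $1$ and slot $1$ are constant. We run Section~\ref{sec:full} with $M=m$; its analysis only needs $M\ge\max\{|\Omega|,R_0\}$. A game of value $1$ gives a perfect solution, so Lemma~\ref{lem:route} applies.

Conversely, suppose that $R/M^\delta$ pairs can be routed. Lemma~\ref{lem:paths} gives a solution with error $e=O(\delta\log M+1)$, and we may take $e\ge1$. By (E2), the edge has deficiency at most $e$ given $(c_1,c_2)$. By biregularity and (E1), $H(\lab_2\mid\slot_2,c)=O(e)$. Then (E3) shows that the edge has deficiency $O(e)$ given $c$. By (E1) again, $H(\lab_3\mid\slot_3,c)=O(e)$.

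Fix a value of $c$ for which these three quantities are $O(e)$. With probability at least $1/2$, both labels have conditional probability $2^{-O(e)}$ given their slots. By~\eqref{eq:KL}, the edges on which this can happen form a $2^{-O(e)}$ fraction of all edges. Now draw an answer for each vertex independently from its conditional law. In expectation, a $2^{-O(e)}$ fraction of the edges is satisfied. For small $\delta$ and large $M$, this exceeds $M^{-\zeta}$. The extension to walls is as in the previous section.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AIM} S.~Aaronson, R.~Impagliazzo, D.~Moshkovitz. AM with multiple Merlins. CCC 2014.
\bibitem{ACGKTZ} M.~Andrews, J.~Chuzhoy, V.~Guruswami, S.~Khanna, K.~Talwar, L.~Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. \emph{Combinatorica} 30, 2010.
\bibitem{AS} S.~Arora, M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica} 23, 2003.
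\bibitem{BCHKS} M.~Bellare, D.~Coppersmith, J.~H{\aa}stad, M.~Kiwi, M.~Sudan. Linearity testing in characteristic two. \emph{IEEE Trans. Inform. Theory} 42, 1996.
\bibitem{BS} E.~Ben-Sasson, M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{BLR} M.~Blum, M.~Luby, R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{JCSS} 47, 1993.
\bibitem{CKS} C.~Chekuri, S.~Khanna, F.~B.~Shepherd. An $O(\sqrt n)$ approximation and integrality gap for disjoint paths and unsplittable flow. \emph{Theory of Computing} 2, 2006.
\bibitem{CDGT} J.~Chuzhoy, M.~Dalirrooyfard, V.~Grinberg, Z.~Tan. A new conjecture on hardness of low-degree 2-CSP's with implications to hardness of Densest $k$-Subgraph and other problems. arXiv:2211.05906.
\bibitem{CK} J.~Chuzhoy, D.~H.~K.~Kim. On approximating node-disjoint paths in grids. APPROX 2015.
\bibitem{CKL} J.~Chuzhoy, D.~H.~K.~Kim, S.~Li. Improved approximation for node-disjoint paths in planar graphs. STOC 2016.
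\bibitem{CKN17} J.~Chuzhoy, D.~H.~K.~Kim, R.~Nimavat. New hardness results for routing on disjoint paths. STOC 2017; arXiv:1611.05429.
\bibitem{CKN18} J.~Chuzhoy, D.~H.~K.~Kim, R.~Nimavat. Almost polynomial hardness of node-disjoint paths in grids. STOC 2018; arXiv:1711.01980.
\bibitem{CKN18b} J.~Chuzhoy, D.~H.~K.~Kim, R.~Nimavat. Improved approximation for node-disjoint paths in grids with sources on the boundary. ICALP 2018; arXiv:1805.09956.
\bibitem{CL} J.~Chuzhoy, S.~Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. \emph{J. ACM} 63, 2016.
\bibitem{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54, 2007.
\bibitem{Din16} I.~Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC, 2016.
\bibitem{GM} O.~Goldreich, O.~Meir. Bridging a small gap in the gap amplification of assignment testers. Comment 3 on ECCC TR05-046, 2007.
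\bibitem{GKRSY} V.~Guruswami, S.~Khanna, R.~Rajaraman, B.~Shepherd, M.~Yannakakis. Near-optimal hardness results and approximation algorithms for edge-disjoint paths and related problems. \emph{JCSS} 67, 2003.
\bibitem{GLRSW} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, K.~Wu. Parameterized inapproximability hypothesis under Exponential Time Hypothesis. STOC 2024.
\bibitem{HKSS} P.~Harsha, M.~Kumar, R.~Saptharishi, M.~Sudan. An improved line-point low-degree test. arXiv:2311.12752.
\bibitem{KS} S.~Kolliopoulos, C.~Stein. Approximating disjoint-path problems using packing integer programs. \emph{Math. Programming} 99, 2004.
\bibitem{LT} R.~Lipton, R.~Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9, 1980.
\bibitem{Mar} G.~Margulis. Explicit constructions of graphs without short cycles and low density codes. \emph{Combinatorica} 2, 1982.
\bibitem{SHpaper} MIT Hardness Group, J.~Brunner, E.~D.~Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650.
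\bibitem{Mos} D.~Moshkovitz. The Projection Games Conjecture and the NP-hardness of $\ln n$-approximating Set-Cover. \emph{Theory of Computing} 11, 2015.
\bibitem{OAI} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026; as cited in~\cite{SHpaper}.
\bibitem{PY} C.~Papadimitriou, M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{JCSS} 43, 1991.
\bibitem{RT} P.~Raghavendra, N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
\bibitem{RS} N.~Robertson, P.~Seymour. Graph minors XIII: The disjoint paths problem. \emph{J. Combin. Theory B} 63, 1995.
\bibitem{Spi} D.~Spielman. Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.
\bibitem{SH} R.~Stearns, H.~Hunt~III. Power indices and easier hard problems. \emph{Math. Systems Theory} 23, 1990.
\end{thebibliography}

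\end{document}
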